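\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dlog}{dlog}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{The growth rate of automorphism groups of\\
surfaces of general type in positive characteristic}
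\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the growth rate of the automorphism groups of minimal
surfaces of general type with bounded irregularity in characteristic
$p \geq 5$. The largest order for $K^2 \leq v$ is
$\exp (v^{\alpha+o(1)})$, where $\alpha=\log 2/\log p$.
We also show, for every $p$ and every irregularity, that the
automorphism group has a normal elementary abelian $p$-subgroup whose
index is bounded by a universal polynomial in $K^2$.
This subgroup is trivial or acts by translations along a pencil of
rational curves.
\end{abstract}

\section*{Introduction}
Let $k$ be an algebraically closed field.
Let $S$ be a minimal smooth projective surface of general type over $k$.
We put $v=K_S^2$.
The group $\Aut (S)$ coincides with the group of birational
automorphisms of $S$, and it is finite by \cite{ML}.
In characteristic zero, its order is bounded by a polynomial in $v$
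by \cite{Cor} and \cite{HS}, and by $42^2 v$ by \cite{Xia}.
Hacon--McKernan--Xu prove a linear bound in every dimension in \cite{HMX}.
These results generalize the Hurwitz bound for curves.
We are interested in what replaces them in characteristic $p>0$.

For curves, Stichtenoth shows in \cite{Sti} that the correct bound is of
degree four in the genus.
Hacon--McKernan--Xu ask in \cite[Question 1.3]{HMX} whether there is a
polynomial bound in the volume in each dimension.
Polynomial bounds for surfaces are studied by Ballico in \cite{Bal}, and
by Zhong in \cite{Zh1} and \cite{Zh2} for fibered surfaces and for
surfaces with negative $c_2$. Our proofs are independent of these works.
In a different context, Voloch constructs non-smooth curves over
function fields with arbitrarily many rational points in \cite{Vol}
(see also \cite{AV}).
His curves are forms of the additive group as in \cite{Rus}, so their
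rational points act on the associated surfaces.
We check in Section \ref{sec:ex}, for a variant of these curves, that
this rules out a polynomial bound, even for $p$-subgroups.
The problem is then to find the correct upper bound, and to see whether
there are other sources of large groups.

From now on, $k$ has characteristic $p>0$.
We put $\alpha=\log 2/\log p$.
By the irregularity of $S$, we mean $q=\dim \Alb (S)$.
Our results are as follows.

\begin{thmn}
There are an absolute constant $c$ and a constant $c_p$ depending only
on $p$ with the following properties.
\begin{itemize}
\item
For every $S$, we have
\[
 \log |\Aut (S)| \leq c_p\, (q+1)^{1-\alpha}\, v^{\alpha}\, (\log 2v)^2 .
\]
\item
For every $S$, there is a normal elementary abelian $p$-subgroup $E$ of
$\Aut (S)$ of index at most $(2v)^c$.
If $E \neq 1$, then $\Aut (S)$ preserves a pencil of rational curves,
and $E$ preserves each member of it.
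\item
If $p \geq 5$ and $q_0 \geq 0$ are fixed, the largest order of $\Aut (S)$
for $K_S^2 \leq v$ and $q \leq q_0$ is $\exp (v^{\alpha+o(1)})$ as
$v \to \infty$.
\end{itemize}
\end{thmn}

These are Theorem \ref{thm:upper}, Theorem \ref{thm:str} and
Theorem \ref{thm:sharp}.
We do not know whether the factor $(q+1)^{1-\alpha}$ can be removed, and
we do not determine the optimal exponent for $p=2,3$.

The proof of the upper bound has two parts.
First, we attach a pencil of pluricanonical curves to each tangent
direction of $S$, in the manner of Weierstrass points.
If two of these pencils are independent, the automorphisms are described
by boundedly many parameters, and B\'ezout's inequality gives a
polynomial bound.
Otherwise, we get an invariant fibration, and we show that only
translations in its fibers can be numerous.

Next, we record these translations in a subspace $U_0 \subset K^r$,
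where $K$ is the function field of the base, and take its iterated
Frobenius roots $U_0 \subset U_1 \subset \cdots$.
A priori, the dimension may be multiplied by $p$ at each step.
However, each new dimension lowers the height of the subspace by a
definite amount, while the height is bounded in terms of the dimension.
Comparing the two estimates, we see that the dimension at most doubles
on average. This is the origin of the exponent $\alpha$.
The comparison begins with a Wronskian inequality of the kind used in
\cite{SV}.

The paper is organized in five sections.
In Section \ref{sec:count}, we count the automorphisms that move two
functions within a given family.
In Section \ref{sec:str}, we construct the subgroup $E$.
In Section \ref{sec:height}, we study Frobenius roots of subspaces over
a function field.
In Section \ref{sec:upper}, we apply this to $E$.
In Section \ref{sec:ex}, we show that the exponent is optimal.

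\subsection*{Notation}
We put $G=\Aut (S)$, $L=k(S)$ and $\delta=25v$, and regard $G$ as the
automorphism group of $L$ over $k$.
The letter $c$ denotes an absolute constant and $c_p$ a constant
depending only on $p$. Their values may change from line to line.
We say that a quantity is \emph{small} if it is at most $\delta^c$.
We use B\'ezout's inequality in the following form
(\textit{cf.}\ \cite{Hei}): for a closed subset of $\bA^m$ defined by
polynomials of degree at most $N$, the sum of the degrees of the
irreducible components is at most $N^m$.

\section{Counting automorphisms}\label{sec:count}
\subsection{Pluricanonical coordinates}
We put $V_D=H^0(S,\cO_S(5DK_S))$ for $D \geq 0$, and $V=V_1$.
By \cite{Eke}, the space $V$ embeds the canonical model of $S$ as a
surface of degree $\delta$.
In particular, $\dim V \leq \delta+2$, the quotients of elements of $V$
generate $L$, and $G$ acts faithfully on $V$.

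We say that $\varphi \in L$ has \emph{level} at most $D$ if it is a
quotient of two elements of $V_D$.
If $\varphi$ and $\psi$ are algebraically independent and have levels
at most $D$ and $D'$, then
\begin{equation}\label{eq:deg}
 [L:k(\varphi,\psi)] \leq \delta D D' .
\end{equation}
Indeed, the left hand side is the intersection number of the moving
parts of the two pencils on a blow-up of $S$, and $K_S$ is nef.

We take general $s_0,\ldots,s_3 \in V$ and put $\xi_i=s_i/s_0$.
Then $\bigoplus_D V_D$ is integral and generically separable of degree
$\delta$ over $k[s_0,s_1,s_2]$, and $s_3$ is a primitive element.
Let $\Phi(\xi_1,\xi_2,\xi_3)$ be its dehomogenized minimal polynomial,
and put $\Phi_3=\partial \Phi/\partial \xi_3$.
The derivative of the minimal polynomial multiplies the integral closure
into $k[s_0,\ldots,s_3]$. Hence we can write
\begin{equation}\label{eq:poly}
 s/s_0^D=A_s(\xi)/\Phi_3(\xi) \quad \textrm{for $s \in V_D$},
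\end{equation}
where $A_s$ is a polynomial of degree at most $D+\delta-1$ which depends
linearly on $s$.
Let $X \subset \bA^3$ be the surface $\Phi=0$.
We identify its open subset $X^0$ defined by $\Phi_3 \neq 0$ with an open
subset of $S$.

\subsection{Families of functions}
\begin{lem}\label{lem:lin}
Consider a system of at most $N$ inhomogeneous linear equations whose
coefficients are polynomials on $\bA^m$ of degree at most $N$.
The set of points where it has a solution is a union of at most
$(N+1)N^{2m}$ irreducible sets.
\end{lem}
\begin{proof}
This set is the union, for $0 \leq \rho \leq N$, of the loci where the
augmented matrix has rank at most $\rho$ and the coefficient matrix has
rank at least $\rho$.
Each locus is open in a closed set defined by minors, whose degrees are
at most $N^2$.
\end{proof}

\begin{prop}\label{prop:count}
Let $m \geq 0$ and $D \geq 1$.
Let $f_1,\ldots,f_4 \in V_D \otimes k[\lambda_1,\ldots,\lambda_m]$ be of
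degree at most $D$ in $\lambda$.
Let $\varphi,\psi \in L$ be algebraically independent and of level at
most $D$.
Let $\Sigma$ be the set of $\gamma \in G$ such that
\begin{equation}\label{eq:fam}
 \gamma \varphi=f_1(\lambda)/f_2(\lambda), \quad
 \gamma \psi=f_3(\lambda)/f_4(\lambda)
\end{equation}
for some $\lambda \in k^m$ with $f_2(\lambda)f_4(\lambda) \neq 0$.
Then $|\Sigma| \leq (\delta D)^{c(m+1)}$.
\end{prop}
\begin{proof}
Let $I_{\lambda} \subset k[\xi,\xi']$ be the ideal generated by
$\Phi(\xi)$, $\Phi(\xi')$ and the two polynomials obtained by clearing
denominators in
\[
 \varphi(\xi)=\frac{f_1(\lambda)}{f_2(\lambda)}(\xi'), \quad
 \psi(\xi)=\frac{f_3(\lambda)}{f_4(\lambda)}(\xi')
\]
using \eqref{eq:poly}.
It defines a subscheme $Y_{\lambda} \subset X \times X \subset \bA^6$.
Every irreducible component of $Y_{\lambda}$ has dimension at least $2$,
and degree at most an integer $N_0 \leq (\delta D)^c$.
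Let $e$ be the inseparable degree of $L/k(\varphi,\psi)$.
We have $e \leq \delta D^2$ by \eqref{eq:deg}.
We put $N=e(\delta+1)N_0+1$.

We fix a general point $P \in X^0$.
Let $Z$ be the set of $(\lambda,P') \in \bA^{m+3}$ such that
$(P,P') \in Y_{\lambda}$ and there are polynomials $a_i$, $a_i'$ for
$0 \leq i \leq 3$ of degree at most $\delta$ satisfying
$a_0(P)=a_0'(P')=1$ and
\begin{equation}\label{eq:Z}
 \bigl( a_0(\xi)\xi_i'-a_i(\xi) \bigr)^e,\
 \bigl( a_0'(\xi')\xi_i-a_i'(\xi') \bigr)^e
 \in I_{\lambda}+\fm^N \quad \textrm{for $1 \leq i \leq 3$},
\end{equation}
where $\fm$ is the ideal of $(P,P')$.
We expand these conditions in $\xi-P$ and $\xi'-P'$ modulo $\fm^N$.
They become linear equations in the $e$-th powers of the coefficients of
$a_i$, $a_i'$ and in the coefficients of the multipliers of the
generators of $I_{\lambda}$.
The condition $(P,P') \in Y_{\lambda}$ adds four equations without
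unknowns.
By Lemma \ref{lem:lin}, the set $Z$ is a union of at most
$(\delta D)^{c(m+1)}$ irreducible sets.

We show that $P'$ takes only finitely many values on $Z$.
Let $(\lambda,P') \in Z$, and let $Y$ be an irreducible component of
$Y_{\lambda}$ through $(P,P')$.
Let $h$ be one of the six polynomials whose $e$-th powers appear in
\eqref{eq:Z}.
Suppose that $h$ does not vanish on $Y$.
Cutting $Y$ by general hyperplanes through $(P,P')$, we get an irreducible
curve through $(P,P')$ of degree at most $N_0$ on which $h$ is not zero.
On its normalization, $h^e$ has a zero of order at least $N$, but has at
most $e(\delta+1)N_0$ zeros. This is a contradiction.
Hence $\xi'$ is a rational function of $\xi$ on $Y$, and conversely.
Since $\dim Y \geq 2$, we see that $Y$ is the graph of a birational
automorphism of $X$ which is regular at $P$ and sends $P$ to $P'$.
Since $G$ is finite, the claim follows.
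Therefore $P'$ takes at most $(\delta D)^{c(m+1)}$ values on $Z$.

For each $\gamma \in \Sigma$, we choose $\lambda$ satisfying
\eqref{eq:fam}, independently of $P$.
The graph of $\gamma$ is a component of $Y_{\lambda}$, and the local ring
of $Y_{\lambda}$ at its generic point is a factor of
$L \otimes_{k(\varphi,\psi)} L$.
For $a \in L$, we have $(a \otimes 1-1 \otimes \gamma a)^e=0$ in this
ring, because $a^e$ is separable over $k(\varphi,\psi)$.
Since $P$ is general, \eqref{eq:Z} holds at the point $(P,P')$ of the
graph, with $a_i$ and $a_i'$ proportional to $A_{\gamma^{-1}s_i}$ and
$A_{\gamma s_i}$.
Thus $(\lambda,P') \in Z$.
Distinct elements of $\Sigma$ give distinct points $P'$, and we obtain
the assertion.
\end{proof}

\begin{cor}\label{cor:ord}
The order of every element of $G$ is small.
\end{cor}
\begin{proof}
Assume that the order of $\gamma$ is prime to $p$.
Then $\gamma$ is diagonalizable on $V$.
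We take algebraically independent quotients $\varphi$, $\psi$ of
eigenvectors, and apply Proposition \ref{prop:count} to the family
$(\lambda_1 \varphi,\lambda_2 \psi)$.

Assume that $\gamma$ has order $p^a>1$.
Then $(\gamma-1)^{\dim V}=0$ on $V$, so $p^{a-1}<\dim V$.
It remains to bound $p$, and we may assume $p>\dim V$.
Then $\gamma^i=\sum_{j<\dim V} \binom{i}{j}(\gamma-1)^j$ is a polynomial
in $i$ on $V$.
We apply Proposition \ref{prop:count} with $m=1$ to
$(\gamma^i \xi_1,\gamma^i \xi_2)$.
\end{proof}

\section{Structure of the automorphism group}\label{sec:str}
\subsection{An invariant pencil}
A \emph{flag} is a pair $\ff=(P,\ell)$ of a point $P \in S$ and a line
$\ell \subset T_P S$.
For $0 \neq s \in V$, we put $\nu_{\ff}(s)=(a,b)$, where $a$ is the
multiplicity of $s$ at $P$, and $b$ is the order of vanishing at $\ell$ of
the leading form of $s$.
We order $\bZ^2$ lexicographically.
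Then $\nu_{\ff}$ defines a filtration on $V$ whose graded pieces have
dimension at most one (\textit{cf.}\ \cite[\S 1.1]{LM}).
Let $V_{\ff}$ be its two-dimensional step.
The map $\ff \mapsto V_{\ff}$ is $G$-equivariant.

We view $X^0 \times \bA^1 \subset \bA^4$ as a dense open set of flags,
where $(P,\lambda)$ corresponds to the line $d\xi_2=\lambda\, d\xi_1$
at $P$.

\begin{lem}\label{lem:flag}
There are polynomial maps $f,f' \colon \bA^4 \to V$ of small degree such
that $f(\ff)$, $f'(\ff)$ is a basis of $V_{\ff}$ for all $\ff$ in a dense
open subset $\Omega$ of $X^0 \times \bA^1$.
\end{lem}
\begin{proof}
At $P=(P_1,P_2,P_3)$, we expand $A_s$ in the local parameters
$\xi_1-P_1$ and $\xi_2-P_2$, and substitute $\xi_1-P_1=t_1$ and
$\xi_2-P_2=(\lambda+t_2)t_1$.
Then $\nu_{\ff}(s)$ is the least $(a,b)$ such that $t_1^a t_2^b$ appears.
It satisfies $b \leq a \leq \delta$, because $s$ defines a hyperplane
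section of a surface of degree $\delta$.
Solving $\Phi=0$ for $\xi_3$ recursively, we see that the coefficients of
$t_1^a t_2^b$ for $a \leq \delta$ become polynomials of small degree in
$(P,\lambda)$ after multiplication by $\Phi_3(P)^{2\delta}$.
Hence, at the generic flag, $V_{\ff}$ is the kernel of a matrix whose
size and entries' degrees are small.
Cramer's rule gives a basis $f$, $f'$.
On a dense open set, it specializes to a basis of the kernel of the
specialized matrix.
This kernel is a two-dimensional step of the filtration, so it is
$V_{\ff}$.
\end{proof}

\begin{prop}\label{prop:pencil}
Either $|G|$ is small, or there is a $G$-stable subfield $K \subset L$ of
transcendence degree one which is algebraically closed in $L$ and
contains a non-constant function $x_0$ of level one.
\end{prop}
\begin{proof}
We may assume that $\Omega$ is $G$-stable.
For $\ff \in \Omega$, we put $\varphi_{\ff}=f(\ff)/f'(\ff)$.
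Let $K_{\ff}$ be the algebraic closure of $k(\varphi_{\ff})$ in $L$.
If $K_{\ff}$ is independent of $\ff$, it has the required properties.
Otherwise, we take $\ff,\ff' \in \Omega$ with $K_{\ff} \neq K_{\ff'}$.
Then $\varphi_{\ff}$ and $\varphi_{\ff'}$ are algebraically independent.
For every $\gamma \in G$, the function $\gamma \varphi_{\ff}$ is a quotient
of two linear combinations of $f(\gamma \ff)$ and $f'(\gamma \ff)$, and
similarly for $\ff'$.
Hence $|G|$ is small by Proposition \ref{prop:count} with $m=16$.
\end{proof}

\subsection{Action on the base and the fibers}
In this subsection, except in its last theorem, we assume that $K$ is
given as in Proposition \ref{prop:pencil}.
Let $B$ be the smooth projective curve with function field $K$, and let
$g$ be its genus.
Let $Y$ be the regular projective curve over $K$ with function field $L$.
It is geometrically integral by \cite[Lemma 7.2]{Bad}.
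If $x \in K \setminus k$ and $y \in L \setminus K$ have level one, then
\eqref{eq:deg} gives
\begin{equation}\label{eq:xy}
 [K:k(x)] \leq \delta, \quad [L:K(y)] \leq \delta .
\end{equation}

\begin{lem}\label{lem:genus}
We have $g \leq q$, $g \leq \delta^2$ and $p_a(Y) \leq \delta^2$.
\end{lem}
\begin{proof}
The Jacobian of $B$ is a quotient of $\Alb (S)$.
The curve $B$ is dominated by a general hyperplane section of the
canonical model, which has degree $\delta$.
Since $L/K$ is separable, we have $L=K(y_1,y_2)$ for general
$y_1,y_2 \in s_0^{-1}V$.
By \eqref{eq:xy}, the curve $Y$ is the normalization of a curve in
$\bP^1_K \times \bP^1_K$ of bidegree at most $(\delta,\delta)$.
\end{proof}

\begin{lem}\label{lem:curve}
Let $\Gamma$ be a finite group of automorphisms of a smooth projective
curve over an algebraically closed field of characteristic $p$.
Assume that the genus and the orders of the elements of $\Gamma$ are
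small.
Then either $|\Gamma|$ is small, or the curve is $\bP^1$ and $\Gamma$ has a
normal Sylow $p$-subgroup of small index which consists of translations
in some coordinate.
\end{lem}
\begin{proof}
Let $n$ be the largest order of an element.
In genus at least two, $|\Gamma|$ is at most a constant times the fourth
power of the genus by \cite{Sti}.
In genus one, we have $|\Gamma| \leq 24n^2$.
In genus zero, we use Dickson's classification
(\textit{cf.}\ \cite{VM}).
The group is an extension of a cyclic group of order prime to $p$ by a
group of translations, or it is dihedral, or has order at most $60$, or
is $\mathit{PSL}_2(\bF_{p^a})$ or $\mathit{PGL}_2(\bF_{p^a})$.
In the last two cases we have $p^a \leq 2n$.
\end{proof}

\begin{prop}\label{prop:base}
The image of $G$ in $\Aut (B)$ has small order.
\end{prop}
\begin{proof}
Let $G_p$ be a Sylow $p$-subgroup of $G$.
By Corollary \ref{cor:ord}, Lemma \ref{lem:genus} and
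Lemma \ref{lem:curve}, we may assume that $K=k(x)$ and
$\gamma x=x+a(\gamma)$ with $a(\gamma) \in k$ for $\gamma \in G_p$.
It suffices to show that $A=a(G_p)$ has small order.
We may assume $|A|>\delta$.
After a fractional linear change of $x_0$, the polar divisor of $x$ is
bounded by that of $x_0$. Hence $x$ has level one.

We take a $G_p$-invariant $0 \neq s \in V$.
The image of $s^{-1}V$ in the additive quotient $L/K$ is a non-zero
representation of $G_p$.
Hence there is $y \in s^{-1}V \setminus K$ such that
\[
 b_{\gamma}=\gamma y-y \in K \cap s^{-1}V
 \quad \textrm{for $\gamma \in G_p$}.
\]
The elements of $K \cap s^{-1}V$ have degree at most $\delta$ in $x$ by
\eqref{eq:xy}.
Their poles are among those of a general element, so they form an
$A$-stable set of at most $\delta$ points.
Thus each $b_{\gamma}$ is a polynomial in $x$ of degree at most $\delta$.

We put $M=\{ b_{\gamma} \mid a(\gamma)=0 \}$ and $M_0=M \cap k$.
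These are finite additive groups, stable under translation of $x$ by $A$.
Proposition \ref{prop:count} for the family $(x,y+\lambda)$ shows that
$|M_0|$ is small.
If $M \neq M_0$, then $A$ fixes a non-zero element of $M/M_0$.
Its representative $b$ is non-constant and satisfies $b(A) \subset b(0)+M_0$.
This gives $|A| \leq \delta |M_0|$.

Assume that $M=M_0$.
We put $D=\delta |M_0|$ and may assume $|A|>D$.
Since $y_1=\prod_{b \in M_0}(y-b)$ is an additive polynomial in $y$, the
difference $\gamma y_1-y_1$ is a polynomial in $x$ of degree at most $D$
which depends only on $a=a(\gamma)$.
We denote it by $b_a'$. We have
\[
 b'_{a+a'}(x)=b_a'(x+a')+b'_{a'}(x) .
\]
Let $R$ be the polynomial of degree less than $|A|$ with $R(a)=b_a'(0)$
for $a \in A$.
Then $b_a'(x)=R(x+a)-R(x)$, because the two sides agree on $A$.
For $i>D$, the coefficient of $x^i$ in $R(x+x')-R(x)-R(x')$ vanishes for
all $x' \in A$, and hence is zero.
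By symmetry, this polynomial has total degree at most $2D$.
Therefore $R=R_0+R_1$, where $\deg R_0 \leq 2D$ and $R_1$ is additive.
The function $y_2=y_1-R_0(x)$ has small level, does not belong to $K$, and
satisfies
\[
 \gamma y_2=y_2+R_1(a(\gamma)) \quad \textrm{for $\gamma \in G_p$}.
\]
Hence $|G_p|$ is small by Proposition \ref{prop:count} for the family
$(x+\lambda_1,y_2+\lambda_2)$.
\end{proof}

\begin{thm}\label{thm:str}
For every $S$, there is a normal elementary abelian $p$-subgroup
$E \subset G$ with $[G:E] \leq (2v)^c$.
If $E \neq 1$, there is a field $K$ as in Proposition \ref{prop:pencil}
such that $E$ acts trivially on $K$ and $Y$ is geometrically rational.
\end{thm}
\begin{proof}
If $|G|$ is small, we put $E=1$.
Otherwise, we take $K$ as in Proposition \ref{prop:pencil}.
The kernel $G_0$ of $G \to \Aut (B)$ has small index by
Proposition \ref{prop:base}.
We apply Lemma \ref{lem:curve} to the action of $G_0$ on the normalization
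of $Y$ over an algebraic closure of $K$.
If $|G_0|$ is small, we again put $E=1$.
Otherwise, let $E$ be the unique Sylow $p$-subgroup of $G_0$.
\end{proof}

\section{Heights of subspaces}\label{sec:height}
In this section, $B$ is any smooth projective curve of genus $g$ over $k$,
and $K=k(B)$.

\subsection{Frobenius roots}
A subspace $U \subset K^r$ is the generic fiber of a subbundle of
$\cO_B^r$.
Let $\cE(U)$ be the dual of this subbundle, which is a quotient of
$\cO_B^r$.
The \emph{height} of $U$ is $h(U)=\deg \cE(U)$.
Since $\cE(U)$ is globally generated, we have $h(U) \geq 0$, and every line
subsheaf of $\cE(U)$ has degree at most $h(U)$.

Let $F(U)$ be the span of the coordinatewise $p$-th powers of the elements
of $U$.
Then $h(F(U))=p\,h(U)$.
We fix $t \in K \setminus K^p$.
A subspace is of the form $F(U)$ if and only if it is stable under $d/dt$,
as we see from its reduced echelon basis.

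We write each $u \in K^r$ as $\sum_{i=0}^{p-1} t^i u_i^p$.
The \emph{Frobenius root} $C(U)$ is the span of the $u_i$ for all
$u \in U$.
It is the smallest subspace $U'$ such that $U \subset F(U')$.
The operation $C$ commutes with sums, and we have $C(F(U))=U$ and
$\dim C(U) \leq p \dim U$.

We write $F$ also for the absolute Frobenius of $B$.
A vector $a$ is orthogonal to $C^n(U)$ if and only if $a^{p^n}$ is
orthogonal to $U$.
Hence the map $\cO_B^r \to F^n_* \cE(U)$ adjoint to $\cO_B^r \to \cE(U)$
induces an injection
\begin{equation}\label{eq:inj}
 \cE(C^n(U)) \hookrightarrow F^n_* \cE(U),
\end{equation}
which is compatible with inclusions of subspaces.

Let $\overline{U}$ be the smallest subspace defined over $k$ that contains
$U$. We put $w(U)=\dim \overline{U}$.
Since $F$ is bijective on the subspaces defined over $k$, we have
$F(\overline{C(U)})=\overline{U}$.
Further, $w(U)$ is the rank of $k^r \to H^0(B,\cE(U))$, and $\cE(U)$ contains
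$\cO_B^{\dim U}$ with cokernel of length $h(U)$. Thus
\begin{equation}\label{eq:w}
 w(C(U))=w(U), \quad w(U) \leq \dim U+h(U).
\end{equation}

We need only the following elementary estimate for direct images under
Frobenius. See \cite{Sun} for finer results.

\begin{lem}\label{lem:slope}
Let $\cG$ be a vector bundle on $B$ whose line subsheaves have degree at
most $\mu$.
For every subsheaf $\cS \subset F^n_* \cG$, we have
$\deg \cS \leq (\mu/p^n+g) \rk \cS$.
\end{lem}
\begin{proof}
Let $\cN$ be a line bundle of degree $\lfloor \mu/p^n \rfloor+1$.
Then $\Hom (\cN,F^n_* \cG)=\Hom (\cN^{p^n},\cG)=0$.
Hence $\chi(\cS \otimes \cN^{-1}) \leq 0$, and the claim follows from the
Riemann--Roch theorem.
\end{proof}

\subsection{Growth of dimensions}
\begin{prop}\label{prop:double}
Assume $p \geq 3$.
Let $U_0 \subset K^r$ be a subspace which is a hyperplane in $C(U_0)$.
We put $U_n=C^n(U_0)$.
If $n=0$ or $p^n g \leq h(U_0)$, then
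\[
 \dim U_n \leq 100 \cdot 2^n (\dim U_0+1).
\]
\end{prop}
\begin{proof}
We have $U_i \subset U_{i+1}$ for all $i$. We put
\[
 \rho_i=\dim U_i, \quad \kappa_i=\rho_{i+1}-\rho_i, \quad h_i=h(U_i).
\]
The space $U_0$ is a hyperplane in $F(U_1)$.
The latter is stable under $d/dt$, and $U_0$ is not, since
$\dim C(U_0)>\dim U_0$.
In particular, $U_0$ is not defined over $k$, so $h_0>0$.
Differentiation gives a non-zero linear map
\[
 \cE(U_0)^{\vee} \to
 \bigl( \cE(F(U_1))^{\vee}/\cE(U_0)^{\vee} \bigr) \otimes \Omega_B^1 .
\]
The target is a line bundle of degree $h_0-ph_1+2g-2$.
Its dual is a subsheaf of $\cE(U_0)$, and hence has degree at most $h_0$.
We obtain
\begin{equation}\label{eq:wr}
 p h_1 \leq 2h_0+2g .
\end{equation}

We put $x_i=h_0/p^i$.
By \eqref{eq:inj} and Lemma \ref{lem:slope}, we have
\begin{equation}\label{eq:up}
 h_i \leq \rho_i (x_i+g).
\end{equation}
Let $\cK_i$ be the kernel of the surjection $\cE(U_{i+1}) \to \cE(U_i)$.
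It has rank $\kappa_i$ and degree $h_{i+1}-h_i$.
Applying \eqref{eq:inj} to $U_0 \subset U_1$, we get
$\cK_i \subset F^i_* \cK_0$.
The line bundle $\cK_0$ has degree at most $-(1-2/p)h_0+g$ by
\eqref{eq:wr}.
Hence Lemma \ref{lem:slope} gives
\begin{equation}\label{eq:down}
 h_{i+1} \leq h_i-\kappa_i \bigl( (1-2/p)x_i-2g \bigr).
\end{equation}

We put $\eta_i=h_i/x_i$ and $\varepsilon_i=g/x_i$.
Then \eqref{eq:up} and \eqref{eq:down} become
\[
 0 \leq \eta_i \leq (1+\varepsilon_i)\rho_i, \quad
 \eta_{i+1} \leq p\eta_i-(p-2)\kappa_i+2p\varepsilon_i \kappa_i .
\]
We consider $\Psi_i=(p-2)\rho_i+\eta_i$.
Using $\kappa_i \leq (p-1)\rho_i \leq 2(p-2)\rho_i$, we have
\begin{align*}
 \Psi_{i+1}
 &\leq (p-2)\rho_i+2\eta_i+(p-2)\eta_i+2p\varepsilon_i \kappa_i \\
 &\leq 2\Psi_i+(4p+1)\varepsilon_i (p-2)\rho_i
 \leq 2(1+3p\varepsilon_i)\Psi_i .
\end{align*}
The assumption gives $\sum_{i<n} \varepsilon_i \leq 1/(p-1)$.
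Hence $\Psi_n \leq \exp (9/2)\, 2^n \Psi_0$.
The claim follows, since $\exp (9/2)<100$ and
$\Psi_0=(p-2)\rho_0+1$.
\end{proof}

Let $K'$ be the perfect closure of $K$.
We identify subspaces of $K^r$ with the subspaces of $K'^r$ defined over
$K$.
Let $\tau \in K'^r$ be a vector whose coordinates are linearly independent
over $\bF_p$.
Then $\tau,\tau^p,\ldots,\tau^{p^{r-1}}$ are linearly independent, since
their Moore determinant is not zero.
Let $T_j$ be the $K'$-span of $\tau,\tau^p,\ldots,\tau^{p^j}$.

\begin{prop}\label{prop:span}
Let $J \leq r-2$.
Assume that $T_J$ is defined over $K$ and that $T_0$ is not.
Let $0 \neq z \in T_J \cap K^r$, and let $d \geq 1$ satisfy $h(Kz) \leq d$.
Then the $k$-span of the coordinates of $z$ has dimension at most
\[
 c_p\, (J+1)(g+1)^{1-\alpha} d^{\alpha} .
\]
\end{prop}
\begin{proof}
The dimension in question is $w(Kz)$, which is at most $d+1$ by
\eqref{eq:w}.
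Hence we may assume $p \geq 3$ and $d \geq g+1$.

Let $j$ be the least integer such that $T_j$ is defined over $K$.
Then $1 \leq j \leq J$.
The space
\[
 U_0=T_j \cap F(T_j)=F(T_{j-1})
\]
is defined over $K$ and has dimension $j$.
Its Frobenius root is the smallest subspace defined over $K$ that contains
$T_{j-1}$, which is $T_j$.
Thus Proposition \ref{prop:double} applies, with $U_1=T_j$.
We have
\begin{equation}\label{eq:TJ}
 T_J=U_1+F(U_1)+\cdots+F^{J-j}(U_1).
\end{equation}

We put $d_0=\min (d,h(U_0))$.
Let $n \geq 0$ be the largest integer with $p^n(g+1) \leq d_0$, and put
$n=0$ if there is none. Then
\[
 d_0/p^n \leq p(g+1), \quad
 \dim U_n \leq 100(J+1)\,2^n \leq 100(J+1)
 \Bigl( \frac{d}{g+1} \Bigr)^{\alpha} .
\]

Assume $h(U_0) \leq d$.
The spaces $\overline{U_0} \subset \overline{U_1}$ have the same dimension by
\eqref{eq:w}.
Hence they are equal and stable under $F$, and they contain $T_J$ by
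\eqref{eq:TJ}.
By \eqref{eq:w} and \eqref{eq:up}, we have
\[
 w(Kz) \leq w(U_0)=w(U_n) \leq (p+1)(g+1) \dim U_n .
\]

Assume $d<h(U_0)$.
By \eqref{eq:TJ}, we have $C^n(Kz) \subset T_J+U_{n+1}$.
By \eqref{eq:inj}, \eqref{eq:w} and Lemma \ref{lem:slope}, we have
\[
 w(Kz)=w(C^n(Kz)) \leq (p+1)(g+1)(J+1+p \dim U_n).
\]
In both cases, we obtain the claim.
\end{proof}

\section{Translations along the pencil}\label{sec:upper}
Let $E$ be as in Theorem \ref{thm:str}, and write $|E|=p^r$.
Let $J$ be the least integer with $p^J \geq 4\delta^2$.
Until Theorem \ref{thm:upper}, we assume $r \geq J+2$.
We use the field $K$ and the curve $Y$ of Theorem \ref{thm:str}.

The normalization of $Y_{K'}$ is a smooth curve of genus zero.
The group $E$ has a unique geometric fixed point on it, which is rational
because $K'$ is perfect.
Hence $L \otimes_K K'=K'(T)$ for a coordinate $T$ on which $E$ acts by
translations.
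We take a basis $\gamma_1,\ldots,\gamma_r$ of $E$, and put
\[
 \Delta(\varphi)=(\gamma_i \varphi-\varphi)_{1 \leq i \leq r}
 \quad \textrm{for $\varphi \in K'(T)$}, \qquad \tau=\Delta(T) \in K'^r .
\]
The coordinates of $\tau$ are linearly independent over $\bF_p$, and
$\Delta(T^{p^i})=\tau^{p^i}$.

The map $\bP^1_{K'} \to Y$ is a homeomorphism.
Let $\infty \in Y$ be the image of the pole of $T$, and put
$R=H^0(Y \setminus \{ \infty \},\cO_Y)$.
The curve $Y_{K'}$ has at most $p_a(Y) \leq \delta^2$ singular geometric
points.
Since $|E|>\delta^2$ and $E$ acts freely on $\bA^1$, it is smooth outside
$\infty$. Therefore $R \otimes_K K'=K'[T]$.

As in the proof of Proposition \ref{prop:base}, we take an $E$-invariant
$0 \neq s \in V$ and $y \in s^{-1}V \setminus K$ such that
$\gamma y-y \in K$ for all $\gamma \in E$.
By \eqref{eq:xy}, the geometric poles of $y$ form an $E$-stable set of at
most $\delta$ points.
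Hence $y \in R$ and $1 \leq \deg_T y \leq \delta$.

\begin{lem}\label{lem:rat}
For $J'=J-1$ or $J'=J$, the space $T_{J'}$ is defined over $K$ and contains
$\Delta(y) \neq 0$.
The space $T_0$ is not defined over $K$.
\end{lem}
\begin{proof}
Let $n_0$ be the degree of the closed point $\infty$ of $Y$.
It is a power of $p$, since the residue field embeds in $K'$.
The divisor $\infty$ pulls back to $n_0$ times the pole of $T$.
Hence $n_0$ divides $\deg_T y \leq \delta$, and so divides $p^J$.
We put $R'=H^0(Y,\cO_Y((p^J/n_0)\infty))$.
By flat base change, $R' \otimes_K K'$ is the corresponding space of
sections on $Y_{K'}$.
It consists of polynomials of degree at most $p^J$.

The local ring of $Y_{K'}$ at $\infty$ has colength $p_a(Y)$ in its
normalization.
Hence it contains all the functions vanishing to order at least
$2p_a(Y)$ (\textit{cf.}\ \cite[Chapter IV, no.\ 11]{Ser}).
Since $p^J-p^{J-1} \geq 2\delta^2$, the space $R' \otimes_K K'$ contains all
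the polynomials of degree at most $p^{J-1}$.

We put $A=\{ \varphi \in R' \mid \Delta(\varphi) \in K^r \}$, which contains
$y$.
For $\varphi \in A \otimes_K K'$, the polynomial
$\varphi(T+a)-\varphi(T)-\varphi(a)+\varphi(0)$ vanishes for
$|E|>p^J$ values of $a$.
Hence $\varphi-\varphi(0)$ is additive.
It follows that $A \otimes_K K'$ is the span of
$1,T,T^p,\ldots,T^{p^{J'}}$ for $J'=J-1$ or $J'=J$.
Thus $T_{J'}=\Delta(A) \otimes_K K'$, and the kernel of $\Delta$ on $A$ is
$K$. This shows the first claim.

If $T_0$ is defined over $K$, so is its inverse image in
$A \otimes_K K'$, which is the span of $1$ and $T$.
Then $R$ contains an element $\varphi$ of degree one, and $L=K(\varphi)$.
This is impossible, because $S$ is not ruled.
\end{proof}

\begin{thm}\label{thm:upper}
For every $S$, we have
\[
 \log |G| \leq c_p\, (q+1)^{1-\alpha}\, v^{\alpha}\, (\log 2v)^2 .
\]
\end{thm}
\begin{proof}
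By Theorem \ref{thm:str}, it suffices to bound $|E|$.
We have $J \leq c \log \delta$, so we may assume $r \geq J+2$.
We put $z=\Delta(y)$.
Let $W \subset K \cap s^{-1}V$ be the $k$-span of the coordinates of $z$.
If $\dim W=1$, then $h(Kz)=0$.
Otherwise, $h(Kz)$ is the degree on $B$ of the quotient of two general
elements of $W$.
Hence $h(Kz) \leq \delta$ by \eqref{eq:xy}.
By Proposition \ref{prop:span}, Lemma \ref{lem:rat} and
Lemma \ref{lem:genus}, we have
\[
 \dim W \leq c_p\, (q+1)^{1-\alpha}\, \delta^{\alpha} \log \delta .
\]

Let $\beta_1,\ldots,\beta_m$ be a basis of $W$.
Since $E$ acts trivially on $K$, the map $\gamma \mapsto \gamma y-y$ is a
homomorphism $E \to W$.
We apply Proposition \ref{prop:count} with $D=1$ to the family
$(x_0,y+\sum_i \lambda_i \beta_i)$.
It gives $|E| \leq \delta^{c(m+1)}$, and the assertion follows.
\end{proof}

\section{Optimality of the exponent}\label{sec:ex}
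Assume $p \geq 5$.
Let $n \geq 3$ and $Q=p^n$.
Let $X_n \subset \bP^1 \times \bP^2$ be the surface of bidegree $(Q,p)$
with affine equation
\begin{equation}\label{eq:ex}
 x^p-x=(t^Q-t)y^p ,
\end{equation}
where $t$ is the coordinate of $\bP^1$.
It is integral, since $x^p-(t^Q-t)y^p$ is irreducible over $k(t)$ and
$X_n$ contains no fiber $\bP^2$.
Let $L_n$ be its function field.
The following lemma is a variant of the construction of Voloch in
\cite{Vol} and \cite{AV}.

\begin{lem}\label{lem:points}
The field $L_n$ has at least $p^{2^n}$ automorphisms over $k(t)$.
\end{lem}
\begin{proof}
Each solution of \eqref{eq:ex} in $k[t]^2$ acts by translation.
For a subset $I$ of $\bZ/n\bZ=\{ 0,\ldots,n-1 \}$, we put
$e(I)=\sum_{i \in I} p^i$.
There are $p^{2^n}$ families $(a_I)_I$ in $k$ with $a_{I+1}=a_I^p$, because
an orbit of $I \mapsto I+1$ of length $l$ gives $p^l$ choices.
We have $p\,e(I)=e(I+1)$ if $n-1 \notin I$, and $p\,e(I)=e(I+1)+Q-1$
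otherwise. Hence
\[
 x=\sum_I a_I t^{e(I)}, \quad
 y=\sum_{I \ni n-1} a_I t^{e(I)-p^{n-1}}
\]
is a solution. Distinct families give distinct $x$.
\end{proof}

\begin{prop}\label{prop:ex}
The field $L_n$ has a minimal model $S_n$ of general type with
$\Alb (S_n)=0$ and $K_{S_n}^2 \leq 3p^{n+2}$.
\end{prop}
\begin{proof}
The surface $X_n$ is smooth over $t \neq \infty$: we use the partial
derivative in $x$ on the affine part, and that in $t$ on the line at
infinity.
Let $\widetilde{X}_n$ be a resolution which is an isomorphism there.
We show that $\varphi\, dt \wedge dy$ is regular on $\widetilde{X}_n$ for
$\varphi \in \{ 1,t,y \}$.
Over $t \neq \infty$, this follows from adjunction, since the canonical
sheaf is $\cO(p-3)$.

Let $| \cdot |$ be an absolute value attached to a prime divisor over
$t=\infty$. Then $|t|>1$.
We put $u=x-t^{Q/p}y$. We have
\[
 u^p+ty^p=u+t^{Q/p}y, \quad y^p\, dt=du+t^{Q/p}dy .
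\]
Hence
\[
 \frac{dt \wedge dy}{tyu}
 =\frac{\dlog t \wedge \dlog y}{u}
 =-\frac{\dlog t \wedge \dlog u}{t^{Q/p}y}
 =\frac{\dlog u \wedge \dlog y}{ty^p}.
\]
The last three numerators have at most simple poles.
Thus it suffices to show $|\varphi tyu|<M$, where
$M=\max (|u|,|t^{Q/p}y|,|ty^p|)$.
Note that $|u|^p \leq M$ and $|y|^p \leq M$.
If $M>|t|^5$, then $|\varphi tyu| \leq M^{4/5}<M$.
If $M \leq |t|^5$, then $|y| \leq |t|^{5-Q/p} \leq |t|^{-20}$, and
$|\varphi tyu|<|u| \leq M$.
Therefore the canonical map is generically finite, and $\widetilde{X}_n$ is
of general type.

We put $T=x-(t^Q-t)^{1/p}y$.
Then $x=T^p$ and $L_n \subset k(t^{1/p},T)$.
Hence $\Alb (S_n)=0$.

The dualizing sheaf of $X_n$ is the ample sheaf $\cO(Q-2,p-3)$.
Its pullback to the normalization is the sum of the canonical divisor and
an effective conductor divisor.
Comparing the spaces of sections of their multiples, we obtain
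\[
 K_{S_n}^2 \leq \omega_{X_n}^2=2p(Q-2)(p-3)+Q(p-3)^2 \leq 3p^{n+2}.
 \qedhere
\]
\end{proof}

\begin{thm}\label{thm:sharp}
Let $p \geq 5$ and $q_0 \geq 0$.
Let $A(v)$ be the largest order of $\Aut (S)$ for the minimal surfaces $S$
of general type over $k$ with $K_S^2 \leq v$ and
$\dim \Alb (S) \leq q_0$.
For $v \geq 3p^5$, we have
\[
 \frac{\log p}{16}\, v^{\alpha} \leq \log A(v)
 \leq c_p\, (q_0+1)^{1-\alpha}\, v^{\alpha}\, (\log 2v)^2 .
\]
In particular,
\[
 \lim_{v \to \infty} \frac{\log \log A(v)}{\log v}=\frac{\log 2}{\log p}.
\]
\end{thm}
\begin{proof}
The upper bound is Theorem \ref{thm:upper}.
Let $n \geq 3$ be the largest integer with $3p^{n+2} \leq v$.
Then $2^n>(v/3p^3)^{\alpha} \geq v^{\alpha}/16$.
The lower bound follows from Lemma \ref{lem:points} and
Proposition \ref{prop:ex}.
\end{proof}

\end{document}
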